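\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}

\title[Undecidability of total sign-skew-symmetry]{Undecidability of total sign-skew-symmetry and applications to the Laurent phenomenon and quiver mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An integer matrix defines a cluster algebra precisely when it is totally sign-skew-symmetric. We prove that this condition is undecidable, even for matrices of one fixed size which differ from a skew-symmetric matrix by $1$ in a single entry. More precisely, every recursively enumerable set is the set of parameters at which total sign-skew-symmetry fails along some line of such matrices. As applications, the Laurent phenomenon for exchange recurrences is undecidable, and so is the question whether a quiver can be mutated to one with exactly $k\geq1$ arrows between some two vertices. In the opposite direction, almost all sign-skew-symmetric matrices of a given size are totally sign-skew-symmetric.
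\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

Fomin and Zelevinsky \cite{FZ} attach a cluster algebra to an integer matrix $B$ under one hypothesis: every matrix obtained from $B$ by mutations must be sign-skew-symmetric. Such a matrix is called totally sign-skew-symmetric. The hypothesis involves infinitely many matrices, and it has been checked only for special classes. It holds for skew-symmetrizable matrices and for a family of $3\times3$ matrices \cite[Propositions 4.5 and 4.7]{FZ}. Berenstein, Fomin and Zelevinsky \cite{BFZ} remarked that it is hard to verify, announced a classification in rank $3$, and asked whether it holds for all acyclic sign-skew-symmetric matrices. Huang and Li \cite{HL} proved that it does, by unfolding these matrices to infinite quivers.

The general question remained. Li and Pan \cite[Section 1.2]{LP} single it out as one of the most important open problems on sign-skew-symmetric matrices.

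\medskip\noindent
{\bf Problem.} {\em Under which conditions is a sign-skew-symmetric integer matrix totally sign-skew-symmetric?}
\medskip

Algorithmic questions on mutation have mostly been studied for quivers. Soukup \cite{S} proved that two of them are NP-hard, and mutation-acyclicity was recently shown to be decidable in rank $4$ \cite{AHJL}.

In this paper we show that the Problem has no effective solution. To a system of Diophantine equations we associate a matrix whose mutations search for a solution of the system, and we control its entire mutation class (Theorem \ref{simulation}). Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{main}.} {\em For every recursively enumerable set $\mathcal S\subseteq\N$ there are square integer matrices $B'$ and $B''$ such that, for every $m\in\N$, the matrix $B'+mB''$ is sign-skew-symmetric, differs from a skew-symmetric matrix by $1$ in a single entry, and is totally sign-skew-symmetric if and only if $m\notin\mathcal S$.}
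\medskip

Thus, for all large $n$, no algorithm decides whether an $n\times n$ matrix defines a cluster algebra, and no recursively enumerable list of sufficient conditions covers all the matrices which do (Corollary \ref{undecidable}). The method has three further consequences.

(I) The exchange relations make sense without sign-skew-symmetry, so one may ask directly whether they produce Laurent polynomials.

\medskip\noindent
{\bf Theorem \ref{laurent}.} {\em For all large $n$, it is undecidable whether an $n\times n$ sign-skew-symmetric matrix has the Laurent property.}
\medskip

(II) The two problems shown to be NP-hard in \cite[Theorems 1.1 and 1.2]{S} are undecidable.

\medskip\noindent
{\bf Theorem \ref{quivers}.} {\em Fix $k\geq1$. For all large $n$, it is undecidable whether a quiver with $n$ vertices is mutation equivalent to a quiver with exactly $k$ arrows between some two vertices. It is also undecidable whether mutations can remove all arrows between two given vertices, whether these two vertices are frozen or not.}
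\medskip

(III) Although they cannot be recognized, totally sign-skew-symmetric matrices are abundant.

\medskip\noindent
{\bf Theorem \ref{generic}.} {\em Among the $n\times n$ sign-skew-symmetric matrices with entries in $[-H,H]$, the proportion of totally sign-skew-symmetric ones is $1-O(n^2H^{-1/2})$.}
\medskip

We now outline the proof. Our matrix has two special vertices, and the other vertices form blocks with no arrows inside. Mutating a whole block changes the matrix by the values of an indefinite bilinear form, whose leading terms cancel. The surviving terms store a point $y\in\Z^d$ in the rows of the special vertices. Suitable pairs of blocks move $y$ by affine reflections. One more block tests whether $y$ is a solution, and destroys sign-skew-symmetry if it is.

The main difficulty is that no vertex is frozen. If there is no solution, we must prove that \emph{every} sequence of mutations preserves sign-skew-symmetry. We arrange that the leading terms cancel for no nonempty proper subset of a block, and that an unfinished pair of block mutations creates arrows inside all other blocks. Any departure from the intended computation then leads to a fork, from which one can only return or pass to further forks.

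Forks of quivers are due to Warkentin \cite{W}. The language of ascents and exits comes from Fomin and Neville \cite{FN}, and Ervin \cite{E} studied variants with a pair of non-adjacent vertices. Section \ref{forks} adapts these ideas to sign-skew-symmetric matrices with many non-adjacent vertices. Realizing reflections by mutation loops is suggested by the Weyl group actions of \cite{IIO}, and accumulating a sum in the entry between two special vertices is used in \cite{S}. Apart from the Laurent phenomenon, which is needed for (I), the only outside result in our proofs is the theorem of Davis, Putnam, Robinson and Matiyasevich. We do not determine the smallest rank in which the Problem is undecidable.

The paper is organized as follows. In Section \ref{construct} we construct the matrices, state the Simulation Theorem and deduce Theorem \ref{main}. Sections \ref{forks} and \ref{blocks} prepare its proof: the first gives a criterion for total sign-skew-symmetry, and the second computes the mutations along blocks. The proof is completed in Section \ref{proof}. Section \ref{applications} contains the applications.

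\medskip

We write $\N=\{0,1,2,\dots\}$. A square integer matrix $B=(b_{ij})$ is {\bf sign-skew-symmetric} if, for all $i,j$, either $b_{ij}=b_{ji}=0$ or $b_{ij}b_{ji}<0$. We call its indices {\bf vertices}, write $i\to j$ when $b_{ij}>0$, and call $i,j$ {\bf adjacent} when $b_{ij}\ne0$. For sets of vertices, $U\to V$ means that $i\to j$ for all $i\in U$ and $j\in V$.

For any square integer matrix $B$ with $b_{kk}=0$, the {\bf mutation} $\mu_k(B)=(b'_{ij})$ is given by
\begin{equation}\label{mutation}
b'_{ij}=\begin{cases}-b_{ij}&\text{if } k\in\{i,j\},\\
b_{ij}+\frac12\big(|b_{ik}|b_{kj}+b_{ik}|b_{kj}|\big)&\text{otherwise.}\end{cases}
\end{equation}
It is an involution. Matrices related by a sequence of mutations are {\bf mutation equivalent}, and $B$ is {\bf totally sign-skew-symmetric} if all matrices mutation equivalent to it are sign-skew-symmetric. Quivers are identified with skew-symmetric matrices.

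Suppose that $b_{kl}=0$ for all $k,l$ in a set $S$. Then the mutations $\mu_k$, $k\in S$, commute, and we denote their product by $\mu_S$. It negates the rows and columns indexed by $S$, and adds to every other entry the sum over $k\in S$ of the increments in \eqref{mutation}.

\section{Diophantine systems and totality of sign-skew-symmetric matrices}\label{construct}

\subsection{A normal form for Diophantine systems}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{M}, for every recursively enumerable set $\mathcal S\subseteq\N$ there is an integer polynomial $P(m,y)$ such that $m\in\mathcal S$ if and only if $P(m,y)=0$ has a solution $y$ in integers. Introduce a new unknown for each step in the evaluation of $P$, and express products by $2yy'=(y+y')^2-y^2-y'^2$. This standard reduction gives a system
\begin{equation}\label{system}
E_1(m,y)=\dots=E_r(m,y)=0,\qquad y=(y_1,\dots,y_d)\in\Z^d,
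\end{equation}
with $r,d\geq1$, which is solvable exactly for $m\in\mathcal S$, and in which each $E_\alpha$ is an integer linear combination of $1$, $m$, the $y_\beta$ and the $y_\beta^2$. We fix such a system.

Let $G=\{1,\dots,d\}\times\{\pm1\}$. For $g=(\beta,\delta)\in G$ put $g^*=(\beta,-\delta)$ and
\[
c_g=\tfrac12y_\beta(y_\beta+\delta),\qquad t_g=1-2\delta y_\beta.
\]
Let $\rho_g$ be the involution of $\Z^d$ which replaces $y_\beta$ by $\delta-y_\beta$.

\begin{Lemma}\label{counter}
{\rm(1)} The $c_g$ are nonnegative integers, and $c_g\le 3c_{g^*}+1$.

{\rm(2)} Applying $\rho_g$ replaces $c_g,\ t_g,\ t_{g^*}$ by $c_g+t_g,\ -t_g,\ t_{g^*}+2t_g$ respectively, and fixes all other $c_h$ and $t_h$.

{\rm(3)} The $\rho_g$ generate a group which is transitive on $\Z^d$.

{\rm(4)} We have $E_\alpha=\gamma_\alpha(m)+\sum_{g\in G}\gamma_{\alpha g}c_g$, with $\gamma_{\alpha g}\in\Z$ and $\gamma_\alpha\in\Z+\Z m$.
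\end{Lemma}

\begin{proof}
The inequality in (1) follows from $3c_{g^*}+1-c_g=(\delta y_\beta-1)^2$, and (2) is a substitution. The map $\rho_{(\beta,1)}\rho_{(\beta,-1)}$ adds $2$ to $y_\beta$, and $\rho_{(\beta,1)}$ changes its parity; this gives (3). For (4), use $y_\beta=c_{(\beta,1)}-c_{(\beta,-1)}$ and $y_\beta^2=c_{(\beta,1)}+c_{(\beta,-1)}$.
\end{proof}

\subsection{Sign-skew-symmetric matrices from a Diophantine system}

Put $N=r+2$. Let $K=K^+\sqcup K^-$ be a set with $|K^+|=(N+1)^2$ and $|K^-|=N^2$, and put $p_k=\pm1$ for $k\in K^\pm$. For $a,a'\in\Z^K$ and $S\subseteq K$ write
\[
\la a,a'\ra_S=\sum_{k\in S}p_ka_ka'_k,\qquad \la a,a'\ra=\la a,a'\ra_K.
\]
Let $u\in\Z^K$ be equal to $N$ on $K^+$ and to $N+1$ on $K^-$. Since $N$ and $N+1$ are coprime,
\begin{equation}\label{null}
\la u,u\ra_S=0\quad\text{if and only if}\quad S=\emptyset\ \text{ or }\ S=K.
\end{equation}
Choose vectors $e^+,\ell_1,z_1,\dots,z_r$ supported on $K^+$ and vectors $e^-,\ell_{-1},z_0$ supported on $K^-$, with pairwise disjoint supports, each having one entry $1$, one entry $-1$ and no other nonzero entry. They are orthogonal to each other and to $u$. With $e=e^++e^-$ and $\bar e=e^+-e^-$ we have
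\begin{equation}\label{pairings}
\la e,e\ra=\la\bar e,\bar e\ra=0,\quad \la e,\bar e\ra=4,\quad \la\ell_s,\ell_s\ra=2s,\quad \la z_0,z_0\ra=-2,\quad \la z_\alpha,z_\alpha\ra=2\ \ (\alpha\geq1).
\end{equation}

\begin{Construction}\label{construction}
Fix $\theta,\theta'\in\N$ and positive integers $\lambda,\kappa,\Lambda$. Let $0$ be a new symbol, and choose signs $\ep_{gh}=-\ep_{hg}\in\{\pm1\}$ for distinct $g,h\in G\cup\{0\}$.
\begin{itemize}
\item The {\bf blocks} are copies of $K$, labelled by the pairs $(g,s)\in G\times\{\pm1\}$ and by $Z=(0,1)$. The copies of $K^\pm$ are the {\bf halves} of a block. The vertices are the elements of the blocks and two {\bf special} vertices $v_1,v_{-1}$. For $g\in G$, the blocks $(g,1)$ and $(g,-1)$ are {\bf companions}.

\item For distinct $g,h\in G$ put
\[
f_{hg}=\kappa u,\qquad f_{0g}=\kappa u+\lambda\sum_{\alpha=1}^r\gamma_{\alpha g}z_\alpha,\qquad f_{h0}=0.
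\]

\item Let $I=(g,s)$ and $L=(h,s')$ be distinct blocks. If they are companions, put $\ep_{LI}=s'$ and $A_{LI}=\Lambda uu^T$. Otherwise put $\ep_{LI}=\ep_{hg}$ and
\[
A_{LI}=\Lambda uu^T+D_{LI}+D_{IL}^T+\chi_{LI}\,ee^T,\qquad D_{LI}=\kappa\,u\ell_s^T+s'\ep_{gh}\,f_{hg}e^T.
\]
Here $\chi_{LI}=1$ if $g\in G$ and $L=(g^*,s)$, and $\chi_{LI}=0$ otherwise. Note that $A_{IL}=A_{LI}^T$ and $\ep_{IL}=-\ep_{LI}$.

\item Let $m\in\N$, $y\in\Z^d$ and $\sigma\in\{\pm1\}^G$, and set $\sigma_0=1$. Put
\[
R=\Lambda(1+m)+4\kappa\sum_{g\in G}c_g,\qquad R_g=R-4\kappa c_g\ \ (g\in G),\qquad R_0=R.
\]
For $\nu=\pm1$ and $g\in G$ define
\begin{align*}
X^\nu_{(g,s)}&=R_g\,u+\nu\sigma_gt_g\,\bar e+2s\,\ep_{g^*g}\,c_{g^*}\,e,\\
X^\nu_Z&=R\,u+4\lambda\Big(z_0+\sum_{\alpha=1}^rE_\alpha(m,y)z_\alpha\Big).
\end{align*}

\item The matrix $B_m(y,\sigma)$ has zero diagonal and zero entries inside each block. For $k\in I=(g,s)$ and $j\in L=(h,s')\neq I$, its other entries are
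\begin{gather*}
b_{jk}=\ep_{LI}\,\sigma_h\sigma_g\,p_jp_k\,(A_{LI})_{jk},\qquad
b_{v_\nu k}=-b_{kv_\nu}=\nu s\sigma_g\,p_k\,(X^\nu_I)_k,\\
b_{v_1v_{-1}}=32\lambda^2+\theta,\qquad b_{v_{-1}v_1}=-32\lambda^2-\theta'.
\end{gather*}
\end{itemize}
Finally, let $B_m=B_m(0,(1,\dots,1))$.
\end{Construction}

The size of $B_m$ does not depend on $m$, and its entries are affine functions of $m$. It is skew-symmetric except possibly at the pair $v_1,v_{-1}$.

\subsection{Statement of the Simulation Theorem and undecidability of totality}

\begin{Theorem}[Simulation Theorem]\label{simulation}
Given the system \eqref{system} and $\theta,\theta'\in\N$, one can choose $\lambda,\kappa,\Lambda$ so that, for every $m\in\N$, the matrix $B_m$ is sign-skew-symmetric and the following holds.

{\rm(1)} If \eqref{system} has a solution, then a sequence of mutations at non-special vertices, passing through matrices with zero diagonal, takes $B_m$ to a matrix with $b_{v_1v_{-1}}=\theta$ and $b_{v_{-1}v_1}=-\theta'$.

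{\rm(2)} If \eqref{system} has no solution, then every matrix mutation equivalent to $B_m$ is sign-skew-symmetric, has $b_{v_1v_{-1}}\neq0$, and has all its nonzero entries at least $\theta+\theta'+2$ in absolute value.
\end{Theorem}

The proof occupies Sections \ref{forks}--\ref{proof}. We first draw the main consequence.

\begin{Theorem}\label{main}
For every recursively enumerable set $\mathcal S\subseteq\N$ there are square integer matrices $B'$ and $B''$ such that, for every $m\in\N$, the matrix $B'+mB''$ is sign-skew-symmetric, differs from a skew-symmetric matrix by $1$ in a single entry, and is totally sign-skew-symmetric if and only if $m\notin\mathcal S$.
\end{Theorem}

\begin{proof}
Take a system \eqref{system} for $\mathcal S$, take $(\theta,\theta')=(0,1)$, and write $B_m=B'+mB''$. If $m\in\mathcal S$, Theorem \ref{simulation}(1) gives a matrix with $b_{v_1v_{-1}}=0$ and $b_{v_{-1}v_1}=-1$, which is not sign-skew-symmetric. If $m\notin\mathcal S$, apply Theorem \ref{simulation}(2).
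\end{proof}

\begin{Corollary}\label{undecidable}
For all large $n$, the set of totally sign-skew-symmetric $n\times n$ matrices is $\Pi^0_1$-complete. In particular:

{\rm(1)} it is neither decidable nor recursively enumerable;

{\rm(2)} for matrices outside this set, no computable function of the matrix bounds the number of mutations needed to lose sign-skew-symmetry;

{\rm(3)} if ZFC is consistent, some $n\times n$ matrix is totally sign-skew-symmetric, but not provably so in ZFC.
\end{Corollary}

\begin{proof}
The complement is recursively enumerable, by running through all mutation sequences. Theorem \ref{main}, applied to a $\Sigma_1^0$-complete set, gives completeness for one value of $n$, and adding zero rows and columns gives it for all larger values. This implies (1). A bound as in (2) would give a decision procedure. If ZFC is consistent, it proves total sign-skew-symmetry only of matrices which have this property, since a failure is verified by a finite computation. These proofs can be enumerated, so (3) follows from (1).
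\end{proof}

\section{Forks and exits of sign-skew-symmetric matrices}\label{forks}

In this section we fix an integer $q\geq2$.

\subsection{Notions of fork and exit}

A sign-skew-symmetric matrix is {\bf multipartite} if its nonzero entries have absolute value at least $q$, and the condition $b_{ij}=0$ defines an equivalence relation on the vertices. The equivalence classes are its {\bf parts}. Two vertices are {\bf twins} if their rows have the same signs. A part is {\bf uniform} if any two of its vertices are twins.

A {\bf triangle} is an oriented cycle of length $3$. A triangle on the vertices $i,j,k$ is {\bf ascending at $k$} if
\[
|b_{ik}b_{kj}|\geq2|b_{ij}|\qquad\text{and}\qquad |b_{jk}b_{ki}|\geq2|b_{ji}|.
\]

\begin{Definition}
A multipartite matrix is a {\bf fork} with {\bf return part} $P_0$ if the vertices outside the part $P_0$ can be divided into two sets $U$ and $V$, possibly empty, such that:
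\begin{itemize}
\item[(F1)] $U\to V$;
\item[(F2)] each $k\in P_0$ satisfies $U\to k\to V$ or $V\to k\to U$;
\item[(F3)] every part other than $P_0$ is uniform;
\item[(F4)] every triangle is ascending at each of its vertices outside $P_0$.
\end{itemize}
\end{Definition}

A uniform part $P$ divides the remaining vertices into its two {\bf sides} $P^{\rm in}$ and $P^{\rm out}$, with $P^{\rm in}\to P\to P^{\rm out}$.

\begin{Definition}
An {\bf exit} of a multipartite matrix is a uniform part $P$ such that:
\begin{itemize}
\item[(E1)] every triangle meeting $P$ is ascending at its vertex in $P$;
\item[(E2)] every triangle contained in one side of $P$ is ascending at all its vertices;
\item[(E3)] any two non-adjacent vertices on the same side of $P$ are twins.
\end{itemize}
\end{Definition}

\subsection{A criterion for totality}

\begin{Lemma}\label{exitfork}
Let $P$ be an exit of $B$ and let $\emptyset\neq S\subseteq P$. Then $\mu_S(B)$ is a fork with return part $P$. Vertices adjacent in $B$ are adjacent in $\mu_S(B)$.
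\end{Lemma}

\begin{proof}
Write $\mu_S(B)=(b'_{ij})$, $U=P^{\rm in}$ and $V=P^{\rm out}$. Entries inside $U$ and inside $V$ do not change. For $i\in U$ and $j\in V$ we have
\[
b'_{ij}=b_{ij}+\sum_{k\in S}|b_{ik}b_{kj}|,\qquad b'_{ji}=b_{ji}-\sum_{k\in S}|b_{jk}b_{ki}|.
\]
If $j\to i$, then $i,k,j$ form a triangle for every $k\in S$, and (E1) applies to it. So in all cases
\begin{equation}\label{growth}
b'_{ij}\geq\tfrac12|b_{ik}b_{kj}|\geq q,\qquad -b'_{ji}\geq\tfrac12|b_{jk}b_{ki}|\geq q\qquad(k\in S).
\end{equation}
Hence $\mu_S(B)$ is multipartite, and its parts are $P$ and the nonempty intersections of the old parts with $U$ and with $V$. Conditions (F1) and (F2) hold, and (F3) follows from (E3).

A triangle of $\mu_S(B)$ avoiding $P$ lies in $U$ or in $V$, so it is ascending at all its vertices by (E2). Any other triangle has the form $k\to i\to j\to k$ with $k\in S$, $i\in U$ and $j\in V$. Since $|b_{ik}b_{ki}|\geq4$, the inequalities \eqref{growth} give
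\[
|b_{ki}b'_{ij}|\geq2|b_{kj}|,\qquad |b'_{ji}b_{ik}|\geq2|b_{jk}|.
\]
So this triangle is ascending at $i$. It is ascending at $j$ in the same way, because $|b_{jk}b_{kj}|\geq4$. This proves (F4).
\end{proof}

\begin{Lemma}\label{forkexit}
In a fork, every part $P$ other than the return part $P_0$ is an exit.
\end{Lemma}

\begin{proof}
By (F1), $P$ lies in $U$ or in $V$. Replacing the matrix by its negative if necessary, we may assume that $P\subseteq U$. The part $P$ is uniform by (F3), and (E1) follows from (F4).

By (F1) and (F2), a triangle meeting $P_0$ has the form $k\to i\to j\to k$ with $k\in P_0$, $i\in U$ and $j\in V$. Then $k\to P\to j$, so the triangle is not contained in one side of $P$. Thus (E2) follows from (F4).

Two vertices of $P_0$ on the same side of $P$ satisfy the same alternative in (F2), so they are twins. Together with (F3), this gives (E3).
\end{proof}

\begin{Proposition}\label{criterion}
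Let $\mathcal M$ be a set of multipartite matrices on a common vertex set. Assume that for every $B\in\mathcal M$ and every vertex $k$, either $\mu_k(B)\in\mathcal M$ or $k$ belongs to an exit of $B$. Then every matrix mutation equivalent to a member of $\mathcal M$ is multipartite, and in particular sign-skew-symmetric. Two vertices adjacent in all members of $\mathcal M$ are adjacent in all these matrices.
\end{Proposition}

\begin{proof}
Let $\mathcal M'$ be the smallest set which contains $\mathcal M$, and which contains $\mu_S(B)$ whenever $B\in\mathcal M'$ and $S$ is a subset of an exit of $B$. By Lemma \ref{exitfork}, the conclusions hold for the members of $\mathcal M'$. It remains to show that $\mathcal M'$ is closed under mutation.

Mutations of members of $\mathcal M$ lie in $\mathcal M'$ by assumption. Any other member of $\mathcal M'$ is a fork $\mu_S(B)$, where $B\in\mathcal M'$ and $S$ is a nonempty subset of an exit $P$ of $B$. Its mutation at $k\in P$ is $\mu_{S\triangle\{k\}}(B)$, which lies in $\mathcal M'$. A vertex $k\notin P$ belongs to an exit of $\mu_S(B)$ by Lemma \ref{forkexit}, so the mutation at $k$ also lies in $\mathcal M'$.
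\end{proof}

\section{Mutations along blocks}\label{blocks}

We return to Construction \ref{construction}. From now on, the constants implied by $O(\cdot)$ and $\asymp$ depend only on the system \eqref{system} and on $\theta,\theta'$. We first take $\lambda$ large, and then take $\kappa$ and $\Lambda$ so that
\[
\eta=\frac{\lambda^2}{\kappa}+\frac{\kappa^2}{\Lambda}
\]
is small. Only finitely many such requirements will occur, and none depends on $m$, $y$ or $\sigma$.

\subsection{Sizes of entries and the block formula}

Put $W=1+m+\sum_gc_g$. The numbers $c_g$, $t_g$ and $E_\alpha$ are $O(W)$, while $R\geq\Lambda$ and $R\geq\kappa W$. Lemma \ref{counter}(1) gives $4\kappa c_g\le12\kappa c_{g^*}+4\kappa\le3R_g$. Since $R_g$ is invariant under $\rho_g$, we obtain
\begin{equation}\label{R}
R_g\le R\le4R_g,\qquad R(\rho_gy)\asymp R(y).
\end{equation}
It follows that, for $I=(g,s)$,
\begin{equation}\label{sizes}
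(A_{LI})_{jk}=\Lambda u_ju_k\,(1+O(\eta)),\qquad (X^\nu_I)_k=R_gu_k\,(1+O(\eta)).
\end{equation}
In particular these numbers are positive, and $B_m(y,\sigma)$ is sign-skew-symmetric.

\begin{Lemma}\label{formula}
Let a matrix have zero entries inside a block $I$. Suppose that for each vertex $i\notin I$ there are a sign $\tau_i$ and a vector $a_i\in\Z_{>0}^K$ with $b_{ik}=-b_{ki}=\tau_ip_k(a_i)_k$ for all $k\in I$. Then, for $S\subseteq I$ and $i,j\notin I$, the mutation $\mu_S$ replaces $b_{ij}$ by
\[
b_{ij}+\frac{\tau_i-\tau_j}{2}\,\la a_i,a_j\ra_S.
\]
\end{Lemma}

\begin{proof}
The increment in \eqref{mutation} at $k\in S$ equals $\frac12(\tau_i-\tau_j)p_k(a_i)_k(a_j)_k$.
\end{proof}

The lemma applies to every block $I=(g,s)$ of $B_m(y,\sigma)$. For $j\in L=(h,s')$, the vector $a_j$ is the $j$-th row of $A_{LI}$, and
\begin{equation}\label{tau}
\tau_j=\ep_{LI}\sigma_h\sigma_gp_j,\qquad \tau_{v_\nu}=\nu s\sigma_g,\qquad a_{v_\nu}=X^\nu_I.
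\end{equation}
When $S=I$, only the classes of the $a_i$ modulo $\Z u$ matter, because $u$ is orthogonal to all the $a_i$ and to itself.

\subsection{Moving the point and testing the equations}

\begin{Proposition}\label{move}
Let $I=(g,s)$ with $g\in G$, and let $I'$ be its companion. Apart from negating the rows and columns of $I$, the mutation $\mu_I$ changes $B_m(y,\sigma)$ only as follows.

{\rm(1)} For non-special vertices $i,j\notin I\cup I'$, it adds $(\tau_i-\tau_j)s\kappa^2u_iu_j$ to $b_{ij}$.

{\rm(2)} For $L=(h,s')$ with $h\neq g$, it adds to $X^\nu_L$ the restriction of the vector
\[
4t_g\big(f_{hg}+\chi_{LI}\,s'\ep_{gh}\,e\big)
\]
to the half on which $p_j=\nu s\sigma_h\ep_{gh}$.

Moreover,
\[
\mu_{I'}\mu_I\big(B_m(y,\sigma)\big)=B_m(\rho_gy,\sigma'),
\]
where $\sigma'$ is obtained from $\sigma$ by negating $\sigma_g$.
\end{Proposition}

\begin{proof}
For $j\in I'$ we have $a_j\in\Z u$, so entries involving $j$ receive no increment. For $j\in L=(h,s')$ with $h\ne g$, the rows of $D_{IL}^T$ are multiples of $u$, and therefore
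\[
a_j\equiv\kappa u_j\,\ell_s+\big(s'\ep_{gh}f_{hg}+\chi_{LI}e\big)_j\,e\pmod{\Z u}.
\]
By \eqref{pairings}, for non-special $i,j\notin I\cup I'$,
\[
\la a_i,a_j\ra=2s\kappa^2u_iu_j,\qquad
\la X^\nu_I,a_j\ra=4\nu\sigma_gt_g\big(s'\ep_{gh}f_{hg}+\chi_{LI}e\big)_j.
\]
Also $\la X_I^{1},X_I^{-1}\ra=0$, because the two vectors have equal coefficients at $e$ and opposite coefficients at $\bar e$. By Lemma \ref{formula}, this proves (1) and shows that the entries between the special vertices do not change.

By \eqref{tau}, we have $\tau_j=-\tau_{v_\nu}$ exactly when $p_j=\nu s\sigma_h\ep_{gh}$. For such $j$, the entry $b_{v_\nu j}$ equals $ss'\ep_{gh}(X^\nu_L)_j$, and its increment is $4st_g(s'\ep_{gh}f_{hg}+\chi_{LI}e)_j$. This proves (2).

Now mutate along $I'$. For $i\notin I\cup I'$, the signs $\tau_i$ and vectors $a_i$ attached to $I'$ are still those of $B_m(y,\sigma)$. For $i\in I$ we have $a_i\in\Z u$. So the increments are again given by (1) and (2), with $-s$ in place of $s$.

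The signs $\tau_i$ in (1) do not depend on $s$, so the two increments in (1) cancel. The two halves in (2) are complementary, so $X^\nu_L$ receives the whole vector $4t_gf_{hg}$. If $h=g^*$, it also receives $4t_gs'\ep_{gh}\cdot\frac12(e+p\bar e)$ with $p=\nu s'\sigma_h\ep_{gh}$, which is
\[
2s'\ep_{gh}t_g\,e+2\nu\sigma_ht_g\,\bar e.
\]
By Lemma \ref{counter}(2) and (4), these are exactly the changes in the formulas for $X^\nu_L$ when $y$ is replaced by $\rho_gy$. Finally, $R_g$, $\sigma_gt_g$ and $c_{g^*}$ take the same values at $(y,\sigma)$ and at $(\rho_gy,\sigma')$. Thus $X^\nu_I$ and $X^\nu_{I'}$ are the same at both, and negating the rows and columns of $I\cup I'$ amounts to negating $\sigma_g$.
\end{proof}

\begin{Proposition}\label{test}
The matrix $\mu_Z(B_m(y,\sigma))$ has
\[
b_{v_1v_{-1}}=\theta+32\lambda^2\sum_\alpha E_\alpha(m,y)^2,\qquad
b_{v_{-1}v_1}=-\theta'-32\lambda^2\sum_\alpha E_\alpha(m,y)^2.
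\]
For non-special $i,j\notin Z$, the mutation $\mu_Z$ adds $(\tau_i-\tau_j)(\kappa^2u_iu_j+O(\lambda^2))$ to $b_{ij}$, and adds $O(\lambda^2W)$ to $b_{v_\nu j}$.
\end{Proposition}

\begin{proof}
Here $\tau_{v_\nu}=\nu$, and \eqref{pairings} gives $\la X_Z^1,X_Z^{-1}\ra=32\lambda^2(\sum_\alpha E_\alpha^2-1)$. For $j\in(h,s')$ with $h\in G$,
\[
a_j\equiv\kappa u_j\,\ell_1+\ep_{h0}\,e_j\,\lambda\sum_\alpha\gamma_{\alpha h}z_\alpha\pmod{\Z u}.
\]
Hence $\la a_i,a_j\ra=2\kappa^2u_iu_j+O(\lambda^2)$ and $\la X^\nu_Z,a_j\ra=O(\lambda^2W)$. Apply Lemma \ref{formula}.
\end{proof}

\section{Proof of the Simulation Theorem}\label{proof}

Until the final proof, assume that \eqref{system} has no solution for the given $m$, and put $q=\theta+\theta'+2$.

A {\bf station} is a matrix $B_m(y,\sigma)$ or $\mu_I(B_m(y,\sigma))$, where $I$ is any block. In $B_m(y,\sigma)$ we call all blocks {\bf open}. In $\mu_I(B_m(y,\sigma))$ we call open only $I$ and, if $I\neq Z$, its companion. By Proposition \ref{move}, mutating a station along an open block gives a station.

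\begin{Lemma}\label{stations}
A station is skew-symmetric except possibly at the pair $v_1,v_{-1}$. With $R=R(y)$, there are signs $\sigma_I$, one for each block, such that the following holds.

{\rm(1)} For $j\in L$ and $k\in I\neq L$, we have $b_{jk}=\ep_{LI}\sigma_L\sigma_Ip_jp_k\,\Lambda u_ju_k(1+O(\eta))$.

{\rm(2)} For $k\in I=(g,s)$, the entry $b_{v_\nu k}$ has sign $\nu s\sigma_Ip_k$ and absolute value $\asymp R$. If $I$ is open, its absolute value is $R_gu_k(1+O(\eta))$.

{\rm(3)} Entries inside a half, and entries inside an open block, are zero. In a block which is not open, all arrows go from one half to the other, and all entries between the halves have absolute value $\asymp\kappa^2$.

{\rm(4)} The numbers $b_{v_1v_{-1}}$ and $-b_{v_{-1}v_1}$ are at least $32\lambda^2$ and are $O(\eta R^2)$.
\end{Lemma}

\begin{proof}
For $B_m(y,\sigma)$ use \eqref{R} and \eqref{sizes}. For the other stations, negate the sign of the mutated block and apply Propositions \ref{move} and \ref{test}. Entries between distinct blocks change by $O(\kappa^2)=O(\eta\Lambda)$, which gives (1). The sign $\tau_j$ is constant on each half and opposite on the two halves of a block, which gives (3).

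In Proposition \ref{move}(2), the leading coefficient $R_h(y)$ of $X^\nu_L$ becomes $R_h(\rho_gy)\asymp R$ on one half. All other changes to the vectors $X^\nu_L$, in both propositions, are $O(\lambda^2W)=O(\eta R)$, and the vectors of open blocks do not change. This gives (2). Finally, (4) follows from $1\le\sum_\alpha E_\alpha^2=O(W^2)$ and $W\le R/\kappa$.
\end{proof}

\begin{Lemma}\label{stationexit}
A station is multipartite, and each of its triangles is ascending at all three vertices. Every vertex outside the open blocks belongs to an exit.
\end{Lemma}

\begin{proof}
By Lemma \ref{stations}, a station is multipartite. Its parts are the open blocks, the halves of the other blocks, $\{v_1\}$ and $\{v_{-1}\}$. Two vertices in the same half are twins.

For three pairwise adjacent vertices, the sizes of the entries joining them have one of the forms
\[
(\Lambda,\Lambda,\Lambda),\quad(\Lambda,\Lambda,\kappa^2),\quad(R,R,\kappa^2),\quad(R,R,\Lambda),\quad(R,R,b),
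\]
up to bounded factors, where $b$ is as in Lemma \ref{stations}(4). In each case two of the sizes are $\asymp T$ for some $T\in\{\Lambda,R\}$, and the third is at least $\lambda^2$ and is $O(\eta T^2)$. Since $\lambda$ is large and $\eta$ is small, each size is at most half the product of the other two. So all triangles are ascending at all their vertices.

Let $P$ be a part which is not an open block. It is uniform, and (E1) and (E2) have just been proved. By Lemma \ref{stations}(1) and (2), the two halves of an open block lie on opposite sides of $P$. So two non-adjacent vertices on the same side of $P$ lie in the same half, and (E3) holds.
\end{proof}

\begin{Lemma}\label{partial}
Let $C$ be a station, $I=(g,s)$ an open block of $C$, and $S$ a nonempty proper subset of $I$. Then $\mu_S(C)$ is a fork with return part $I$, in which $v_1$ and $v_{-1}$ are adjacent.
\end{Lemma}

\begin{proof}
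Write $C=(b_{ij})$ and $\mu_S(C)=(b'_{ij})$. By Lemma \ref{stations}, Lemma \ref{formula} applies to $I$, and
\[
(a_i)_k=T_iu_k(1+O(\eta)),
\]
where $T_i=\Lambda u_i$ for non-special $i$ and $T_i=R_g$ for special $i$. All $T_i$ are at least $\Lambda$. Lemma \ref{stations} also shows that $|b_{ij}|=O(\eta T_iT_j)$ for all $i,j\notin I$.

By \eqref{null}, the integer $\phi=\la u,u\ra_S$ is nonzero, and $\la a_i,a_j\ra_S=T_iT_j(\phi+O(\eta))$. Let $U$ consist of the vertices $i\notin I$ with $\tau_i\phi>0$, and $V$ of those with $\tau_i\phi<0$. Entries inside $U$ and inside $V$ do not change, while
\begin{equation}\label{large}
b'_{ij}\geq\tfrac12T_iT_j,\qquad -b'_{ji}\geq\tfrac12T_iT_j\qquad(i\in U,\ j\in V).
\end{equation}
Every block other than $I$ has one half in $U$ and the other in $V$. Thus $\mu_S(C)$ is multipartite, and its parts are $I$, the halves of the other blocks, $\{v_1\}$ and $\{v_{-1}\}$. Conditions (F1)--(F3) follow.

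A triangle avoiding $I$ lies in $U$ or in $V$, so it is a triangle of $C$, and Lemma \ref{stationexit} applies. Any other triangle has vertices $k\in I$, $i\in U$ and $j\in V$. Here $|b_{ik}|=|b_{ki}|\asymp T_i$ and $|b_{jk}|=|b_{kj}|\asymp T_j$. Since $T_i,T_j\geq\Lambda$, the inequalities \eqref{large} show that this triangle is ascending at $i$ and at $j$. This proves (F4).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{simulation}}]
The matrix $B_m$ is sign-skew-symmetric by \eqref{sizes}.

(1) Let $y$ be a solution. The results of Section \ref{blocks} hold whether or not the system is solvable. By Lemma \ref{counter}(3) and Proposition \ref{move}, mutations along blocks take $B_m$ to $B_m(y,\sigma)$ for some $\sigma$. Now apply $\mu_Z$ and Proposition \ref{test}. The diagonal remains zero throughout by Lemma \ref{formula}.

(2) Let $\mathcal M$ be the set of matrices $\mu_S(C)$, where $C$ is a station and $S$ is a subset of an open block $I$ of $C$. It contains $B_m$. If $S=\emptyset$ or $S=I$, then $\mu_S(C)$ is a station. Its mutation at a vertex of an open block lies in $\mathcal M$, and every other vertex belongs to an exit by Lemma \ref{stationexit}. Otherwise $\mu_S(C)$ is a fork with return part $I$ by Lemma \ref{partial}. Its mutation at a vertex of $I$ lies in $\mathcal M$, and every other vertex belongs to an exit by Lemma \ref{forkexit}. The special vertices are adjacent in all members of $\mathcal M$. The assertion now follows from Proposition \ref{criterion}.
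\end{proof}

\section{Applications to the Laurent phenomenon, quivers and generic matrices}\label{applications}

\subsection{The Laurent phenomenon}

A {\bf seed} is a pair $(\mathbf x,B)$, where $B$ is a square integer matrix and $\mathbf x=(x_i)$ is a family of independent variables indexed by its vertices. If $b_{kk}=0$, its mutation at $k$ replaces $B$ by $\mu_k(B)$ and $x_k$ by
\[
x_k'=\frac1{x_k}\Big(\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}}\Big).
\]
We say that $B$ has the {\bf Laurent property} if, for any two seeds obtained from $(\mathbf x,B)$ by mutations, the variables of each are Laurent polynomials in the variables of the other. By \cite[Theorem 3.1]{FZ}, every totally sign-skew-symmetric matrix has the Laurent property.

\begin{Theorem}\label{laurent}
For all large $n$, it is undecidable whether an $n\times n$ sign-skew-symmetric matrix has the Laurent property.
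\end{Theorem}

\begin{proof}
Take $B_m$ as in the proof of Theorem \ref{main}, with $\mathcal S$ undecidable, and add isolated vertices to reach size $n$. If $m\notin\mathcal S$, the Laurent property holds. We show that it fails for $m\in\mathcal S$.

Write $v=v_1$ and $w=v_{-1}$. By Theorem \ref{simulation}(1), some seed has zero diagonal, $b_{vw}=0$ and $b_{wv}=-1$. Denote its variables by $x_i$, and mutate at $v$, $w$, $v$ in turn. These steps keep $b_{vv}=b_{ww}=b_{vw}=0$ and $|b_{wv}|=1$. So the three new variables are
\[
x_v'=\frac{M_1+x_wM_2}{x_v},\qquad x_w'=\frac{M_3+M_4}{x_w},\qquad x_v''=\frac{M_5+x_w'M_6}{x_v'},
\]
where the $M_i$ are monomials in the non-special variables. Hence
\[
x_v''=\frac{x_v}{x_w}\cdot\frac{x_wM_5+(M_3+M_4)M_6}{M_1+x_wM_2}.
\]
Set $x_w=-1$ and all other variables equal to $1$. The last denominator vanishes, while its numerator equals $1$. So $x_v''$ is not a Laurent polynomial.
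\end{proof}

\subsection{Arrow multiplicities in mutation classes}

\begin{Theorem}\label{quivers}
Fix $k\geq1$. For all large $n$, it is undecidable whether a quiver with $n$ vertices is mutation equivalent to a quiver with exactly $k$ arrows between some two vertices. It is also undecidable whether mutations can remove all arrows between two given vertices, whether these two vertices are frozen or not.
\end{Theorem}

\begin{proof}
Take a system \eqref{system} for an undecidable recursively enumerable set $\mathcal S$. For $\theta=\theta'$ the matrix $B_m$ is a quiver, to which we may add isolated vertices. Let $\theta=\theta'=k$. By Theorem \ref{simulation}, an entry $k$ occurs in the mutation class of $B_m$ if and only if $m\in\mathcal S$.

Now let $\theta=\theta'=0$. If $m\in\mathcal S$, the arrows between $v_1$ and $v_{-1}$ can be removed without mutating at these two vertices. If $m\notin\mathcal S$, no sequence of mutations removes them.
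\end{proof}

\subsection{Generic sign-skew-symmetric matrices}

\begin{Theorem}\label{generic}
Among the $n\times n$ sign-skew-symmetric matrices with entries in $[-H,H]$, the proportion of totally sign-skew-symmetric ones is $1-O(n^2H^{-1/2})$.
\end{Theorem}

\begin{proof}
Let $H\geq2$, and suppose that $\sqrt{2H}\le|b_{ij}|\le H$ for all $i\neq j$. Then $B$ is multipartite with $q=2$, its parts are single vertices, and all triangles are ascending at all their vertices. So every part is an exit, and Proposition \ref{criterion} with $\mathcal M=\{B\}$ shows that $B$ is totally sign-skew-symmetric. For each $i<j$ there are $2H^2+1$ choices of $(b_{ij},b_{ji})$, and only $O(H^{3/2})$ of them violate the lower bound.
\end{proof}

For comparison, fix $n\geq3$ and let $H\to\infty$. The proportion of skew-symmetrizable matrices tends to $0$, since they satisfy $b_{12}b_{23}b_{31}=-b_{21}b_{32}b_{13}$. The proportion of acyclic matrices, which are covered by \cite{HL}, tends to $n!/2^{\binom n2}$.

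\end{document}
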